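\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title[Extreme and touching waves with critical layers]{Extreme and touching limits of waves with multiple critical layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We follow steady periodic gravity waves from a laminar flow to a limiting configuration. For every real-analytic vorticity distribution with bounded derivative, and every wavelength, we obtain a curve of monotone waves with only two possible limits: an extreme wave with a corner of $120^\circ$ at its crest, or a wave that touches itself above its trough. For short waves the limit is always extreme, which yields extreme waves with arbitrarily many critical layers. We also show that the global curves constructed by Varholm can be closed loops, even for linear vorticity.
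\end{abstract}
\maketitle

\section{Introduction}
We study two-dimensional steady waves on a layer of inviscid, incompressible fluid, driven by gravity $g>0$ alone. In a frame moving with the wave, the fluid fills a domain $\Omega$ between the bed $B=\{y=0\}$ and a free surface $S$. The surface is a smooth simple curve in $\{y>0\}$, symmetric about $x=0$ and periodic with period $L=2\pi/\kappa$. It need not be a graph.

The flow is described by a stream function $\psi$, which is even and $L$-periodic in $x$ and smooth up to the boundary. Given a vorticity distribution $\gamma$, it satisfies
\begin{equation}\label{eq:problem}
\begin{aligned}
\Delta\psi+\gamma(\psi)&=0&&\text{in }\Omega,\\
\psi&=\mu&&\text{on }S,\\
\psi&=\Upsilon&&\text{on }B,\\
\partial_n\psi=q&:=\sqrt{2(Q-gy)}>0&&\text{on }S,
\end{aligned}
\end{equation}
where $n$ is the outward unit normal and $\mu,\Upsilon,Q$ are constants. The last line is Bernoulli's equation, and says that the surface stays below the stagnation level $y=Q/g$. Flows in the opposite direction are covered by replacing $(\psi,\gamma)$ with $(-\psi,-\gamma(-\,\cdot\,))$.

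We call a solution of \eqref{eq:problem} a \emph{wave}, and call it \emph{laminar} if $\psi$ is independent of $x$. Interior stagnation points, and the \emph{critical layers} of closed streamlines around them, are allowed. Our question is where a curve of such waves can end.

\subsection{Previous work}
Irrotational waves can be continued to an extreme wave with a corner of $120^\circ$ \cite{AFT}. For rotational flows without stagnation, global continuation is due to Constantin and Strauss \cite{CS}, and highest waves were obtained in \cite{KL}. The shape of a stagnant crest is analysed in \cite{Varvaruca,VW}, and more recently in \cite{DYZ}.

Small waves with any number of critical layers were found in \cite{EEW}. Varholm \cite{Varholm} extended such waves to global curves of graphs, for every analytic $\gamma$ with bounded derivative. His theorem leaves four possibilities: the solutions or the parameter become unbounded, the surface approaches the bed, the surface approaches stagnation, or the curve is closed. Whether the last can be excluded was left open.

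Conformal maps make it possible to include overhanging waves. Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV} did this for constant vorticity, and conjectured that their curve ends in a wave of greatest height or in self-intersection on the trough line. Cadiot and Haziot \cite{CH} verified the second outcome for one set of parameters, with computer assistance. Amplitude bounds under additional hypotheses are in \cite{HS}.

For general vorticity, the closest result is that of Wahl\'en and Weber \cite{WW}. Besides stagnation and self-intersection, their alternatives include unbounded norms or parameters, degeneration of the conformal map, contact with the bed, and return to a laminar flow. They reduce this list under further assumptions. Kozlov \cite{Kozlov} showed that the sign of $\psi_x$ is preserved along a curve, and used this to exclude loops when the period is the parameter; see also \cite{KM}. Closed loops do occur for two layers of constant vorticity \cite{FMW}.

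Here we remove every alternative except stagnation and self-contact, with no assumption on $\gamma$ beyond that of \cite{Varholm}, and we construct the limiting wave in both cases. To do so we change the quantity that is held fixed. In \cite{Varholm}, $Q$ is fixed and $\Upsilon$ is tied to $\mu$. We fix $\mu$, leave $\Upsilon$ free, and tie $Q$ to the conformal depth. Some change is unavoidable, since we show that the curves of \cite{Varholm} can be closed.

\subsection{Plan for this article}
Section~\ref{sec:form} casts \eqref{eq:problem} as a fixed-point equation, and Section~\ref{sec:kernel} computes the index of the laminar flows. The closed loop is constructed in Section~\ref{sec:example}. Section~\ref{sec:global} contains the main result, Theorem~\ref{thm:main}. The central step in its proof is Proposition~\ref{prop:compact}, where a balance of vertical momentum keeps the conformal map from degenerating. Theorem~\ref{thm:all} treats arbitrary bifurcation points. In Section~\ref{sec:properties} we prove Theorem~\ref{thm:short}, which gives extreme waves with many critical layers.

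\section{Formulation}\label{sec:form}
\begin{assumption}
The function $\gamma\colon\R\to\R$ is real analytic, and $R:=\sup|\gamma'|<\infty$.
\end{assumption}

We fix $\mu$ and $\kappa$, and write $\langle\,\cdot\,\rangle$ for the mean over a period. As in \cite{CSV,WW}, there are a unique \emph{conformal depth} $h>0$ and a conformal map $f$ from
\[
\Sigma=\{w=\xi+i\zeta:0<\zeta<h\}
\]
onto $\Omega$, real on the real axis, with $f(0)=0$ and $f(w+L)=f(w)+L$. By reflection, $f$ is univalent on $\Sigma^*=\{|\zeta|<h\}$. Let $T=\{\zeta=h\}$. Since $\langle f'\rangle=1$ on horizontal lines,
\begin{equation}\label{eq:mean}
h=\langle\im f|_T\rangle .
\end{equation}
With $\hat\psi=\psi\circ f$ and $\sigma=|f'|$ on $T$, problem \eqref{eq:problem} becomes
\begin{equation}\label{eq:conformal}
\Delta\hat\psi=-|f'|^2\gamma(\hat\psi),\qquad
\hat\psi|_T=\mu,\qquad \hat\psi|_{\zeta=0}=\Upsilon,\qquad \hat\psi_\zeta|_T=q\sigma .
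\end{equation}

We regard $\Upsilon$ as unknown. The triple $(h,Q,g)\in(0,\infty)^3$ depends analytically on a parameter $\tau$ in an open interval $J$, with $Q>gh$. For each $\tau$ there is exactly one laminar flow. It has $f(w)=w$ and $\psi=\overline\psi(y)$, where
\[
\overline\psi''+\gamma(\overline\psi)=0,\qquad \overline\psi(h)=\mu,\qquad \overline\psi'(h)=\lambda:=\sqrt{2(Q-gh)}.
\]

Following an idea of \cite{WW}, we write \eqref{eq:conformal} as a compact perturbation of the identity. Fix $\beta\in(0,1)$, and let $\mc X$ consist of the even, $L$-periodic pairs $(\sigma,\hat\psi)\in C^\beta(T)\times C^\beta(\overline\Sigma)$. Here $\Sigma$ is identified with a fixed strip by scaling $\zeta$. For $\sigma>0$, let $F$ be holomorphic, periodic and real on the real axis, with $\re F=\log\sigma$ on $T$. Define $f$ by $f'=e^F/\langle e^F\rangle$ and $f(0)=0$.

Let $\mc O\subset J\times\mc X$ be the open set where $\sigma>0$, $f$ is injective on $\overline{\Sigma^*}$, and $g\im f<Q$. On $\mc O$, let $\chi$ be the unique periodic solution of
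\[
\Delta\chi=-|f'|^2\gamma(\hat\psi),\qquad \chi|_T=\mu,\qquad \chi|_{\zeta=0}\text{ constant},\qquad \langle\chi_\zeta|_T\rangle=\langle q|f'|\rangle,
\]
and put
\[
\mc K(\tau,\sigma,\hat\psi)=(\chi_\zeta|_T/q,\;\chi).
\]
At a fixed point, the condition on the mean forces $\langle e^F\rangle=1$. The fixed points are therefore exactly the waves. The map $\mc K$ is analytic and locally bounded into $C^{1,\beta}\times C^{2,\beta}$, so it is locally compact. By bootstrapping, fixed points are smooth, and they converge in every $C^k$ when they converge in $\mc O$.

Let $\mc S$ be the closure in $\mc O$ of the non-laminar waves. By Lyapunov--Schmidt reduction, $\mc S$ is locally homeomorphic to a closed semianalytic set. It is thus locally compact and locally path connected \cite{BM}. Consequently its components are open in $\mc S$. Moreover, every point of a non-compact component is the start of a path in that component which eventually leaves each compact set. We call such a path a \emph{ray}.

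\subsection{Linearization around a solution}
Both $\psi_x$ and $\psi_y$ are annihilated by $\Delta+\gamma'(\psi)$. The function $\frac12|\nabla\psi|^2+gy$ is constant on $S$, so its gradient is normal there. As $\nabla\psi=qn$ on $S$, this gives
\begin{equation}\label{eq:robin}
\partial_n\psi_x=b\psi_x,\qquad \partial_n\psi_y=b\psi_y-\frac gq,\qquad
b:=q^{-2}\partial_n\big(\tfrac12|\nabla\psi|^2+gy\big).
\end{equation}
Let $D$ and $S^+$ be the parts of $\Omega$ and $S$ in $\{0<x<L/2\}$. Consider the form
\[
\mc Q(\Phi)=\int_D\big(|\nabla\Phi|^2-\gamma'(\psi)\Phi^2\big)-\int_{S^+}b\Phi^2\,dS
\]
on those $\Phi\in H^1(D)$ that vanish on $\partial D\setminus\overline{S^+}$. Its lowest eigenvalue $E_1$ is simple, with a positive eigenfunction. Pulling back by $f$, we see that $E_1$ and the second eigenvalue $E_2>E_1$ depend continuously on the wave.

A wave is \emph{monotone} if $\psi_x>0$ on $D\cup S^+$. The height then decreases strictly along $S^+$, from the crest on $x=0$ to the trough on $x=L/2$. The first part of the next lemma is a spectral version of a result in \cite{Kozlov}.

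\begin{lemma}[Nodal property]\label{lem:nodal}
If $E_1=0$ at one point of a component $\mc C$ of $\mc S$, then $E_1=0$ on $\mc C$, and every non-laminar wave in $\mc C$ is monotone, possibly after a shift by $L/2$. Every monotone wave satisfies
\begin{equation}\label{eq:stability}
g\int_{S^+}\varphi^2n_y\,dS=g\int_D\partial_y(\varphi^2)\le\int_D\psi_y^2|\nabla\varphi|^2
\end{equation}
for all Lipschitz $\varphi$ vanishing on the bed and the vertical sides of $D$.
\end{lemma}
\begin{proof}
For a non-laminar wave, $\psi_x$ is an eigenfunction with eigenvalue $0$. Hence $\mc S$ is the union of the disjoint closed sets $\{E_1=0\}$ and $\{E_2\le0\}$, and $\mc C$ lies in the first. On $\mc C$, a nonzero $\psi_x$ is the principal eigenfunction, so it has a strict sign in $D$. By \eqref{eq:robin} and the Hopf lemma, it has no zero on $S^+$ either.

A monotone wave has $E_1=0$, and thus $\mc Q\ge0$. Integration by parts and \eqref{eq:robin} give $\mc Q(\psi_y\varphi)=\int_D\psi_y^2|\nabla\varphi|^2-g\int_{S^+}\varphi^2n_y\,dS$.
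\end{proof}

\section{Kernel and local bifurcation}\label{sec:kernel}
At a laminar flow, the coefficient $b$ equals $r:=g/\lambda^2-\gamma(\mu)/\lambda$. For $n\ge1$, let $u$ solve
\[
u''+(\gamma'(\overline\psi)-n^2\kappa^2)u=0,\qquad u(0)=0,\quad u'(0)=1,
\]
and set
\[
d_n(\tau)=u'(h)-ru(h).
\]
The equation $d_n=0$ is the kernel equation of \cite{Varholm}. Each $d_n$ is analytic, and $d_n>0$ for large $n$, locally uniformly in $\tau$. By Sturm--Liouville theory, a nonzero $d_n$ has sign $(-1)^j$, where $j$ counts the negative eigenvalues of
\begin{equation}\label{eq:SL}
-\Phi''+(n^2\kappa^2-\gamma'(\overline\psi))\Phi=E\Phi,\qquad \Phi(0)=0,\quad \Phi'(h)=r\Phi(h).
\end{equation}
For $n=1$, the lowest eigenvalue of \eqref{eq:SL} is $E_1$. Let $\mc X_m\subset\mc X$ be the invariant subspace of pairs with period $L/m$.

\begin{lemma}[Index]\label{lem:index}
If $d_{jm}(\tau)\neq0$ for all $j\ge1$, the laminar flow is a non-degenerate fixed point of $\mc K(\tau,\cdot)$ in $\mc X_m$, with Leray--Schauder index $\prod_{j\ge1}\sgn d_{jm}(\tau)$.
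\end{lemma}
\begin{proof}
The derivative of $\mc K$ preserves Fourier modes. On mode $0$ it maps $(a,\phi)$ to $(0,\tilde\phi)$, where $\tilde\phi''=-\gamma'(\overline\psi)\phi$ and $\tilde\phi(h)=\tilde\phi'(h)=0$. This Volterra operator contributes the factor $1$.

For $n\ge1$, put $k=n\kappa$ and $Y(\zeta)=\sinh(k\zeta)/(k\cosh kh)$. A perturbation $(a,\phi(\zeta))\cos k\xi$ changes $\im f$ by $aY\cos k\xi$, and the derivative acts by
\[
(a,\phi)\mapsto\Big(\frac{\tilde\phi'(h)}\lambda+\frac{gY(h)}{\lambda^2}a,\ \tilde\phi\Big),\qquad
\tilde\phi=G\big(\gamma'(\overline\psi)\phi+2aY'\gamma(\overline\psi)\big).
\]
Here $G$ is the Dirichlet inverse of $k^2-\partial_\zeta^2$. If $(a,\phi)$ is fixed by this map, then $\Phi=\phi-aY\overline\psi'$ solves \eqref{eq:SL} with $E=0$, and $\Phi(h)=-a\lambda Y(h)$. So there is no kernel when $d_n\ne0$.

To find the index we may perturb $k$ and assume that $u(h)\neq0$. By Sturm's oscillation theorem, $I-G\gamma'(\overline\psi)$ has index $\sgn u(h)$. For $a=1$, the solution of $\tilde\phi=\phi$ is $\phi=Y\overline\psi'-\lambda Y(h)u/u(h)$. The Schur complement is therefore
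\[
1-\frac{\phi'(h)}\lambda-\frac{gY(h)}{\lambda^2}=\frac{Y(h)d_n}{u(h)},
\]
and mode $n$ contributes $\sgn d_n$.
\end{proof}

\begin{proposition}[Parity]\label{prop:parity}
Suppose that no $d_n$ vanishes identically. Then every laminar flow at which some $d_n$ changes sign belongs to $\mc S$. For each $n$, a compact component of $\mc S$ contains an even number of laminar flows at which $d_n$ changes sign.
\end{proposition}
\begin{proof}
If $m$ is the largest mode for which $d_m$ changes sign at a given point, the index in $\mc X_m$ jumps there. This proves the first claim.

For the second we use Rabinowitz's counting theorem \cite{Rabinowitz}, see also \cite[\S29]{Deimling}. It states that the jumps of the index sum to zero over any compact, relatively open subset of the closure of the non-trivial solutions. Let $c_n$ count the sign changes of $d_n$ in the given component. Applying the theorem in $\mc X_m$ shows that $\sum_{j\ge1}c_{jm}$ is even for every $m$. Since $c_n=0$ for large $n$, downward induction shows that each $c_n$ is even.
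\end{proof}

\section{An explicit example}\label{sec:example}
In this section only, we use the setting of \cite{Varholm}, with $\gamma(t)=\omega t$, $\omega=k^2$ and $g=\lambda=1$. The surface is $y=1+\eta(x)$, the parameter is $\mu$, and
\[
q=\sqrt{1-2\eta},\qquad \Upsilon=\mu\cos k-P,\qquad P:=k^{-1}\sin k.
\]
The linearization at $\eta=0$ is Fredholm of index zero. Mode $n\geq0$ lies in its kernel exactly when $l(n^2\kappa^2)=1-\omega\mu$, where $l(z)=\sqrt{z-\omega}\coth\sqrt{z-\omega}$. If this holds for $n=1$ alone, transversality is automatic, and \cite[Section 5]{Varholm} provides a global, locally analytic curve. That curve is closed if it remains in a small neighbourhood of the bifurcation point.

\begin{theorem}[Closed loops]\label{thm:loop}
For every $N\geq1$ there are $\omega$, $\kappa$ and such a bifurcation point, whose laminar flow has at least $N$ lines of stagnation points, for which the global curve of \cite{Varholm} is closed.
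\end{theorem}
\begin{proof}
Let $c=\coth1$, and choose $k\in(N\pi,N\pi+\pi/2)$ with $k\cot k=c$. Since $\overline\psi'$ is a sinusoid of frequency $k$, it has at least $N$ zeros in $(0,1)$. Write $m=\sqrt{\kappa^2-\omega}$. At $m=1$ and $\mu=\mu_*:=(1-c)/\omega$, the kernel consists of the modes $0$ and $1$. For $m\ne1$ near $1$ and $\omega\mu=1-m\coth m$, it consists of mode $1$ alone. We take this as our bifurcation point.

Make a Lyapunov--Schmidt reduction at $(\mu,m)=(\mu_*,1)$ that respects Fourier modes. It expresses all nearby solutions as an analytic function of $(a,b,\mu,m)$, where $a$ and $b$ are the first two Fourier coefficients of $\eta$. This function is independent of $x$ when $b=0$, and its $b$-derivative there lies in mode $1$. Hence
\[
\eta=a+b\cos\kappa x+O(b^2)\quad\text{in }C^2,
\]
with remainder orthogonal to $1$ and $\cos\kappa x$.

Both $\sin(ky)$ and $\cos(\kappa x)\sinh(my)$ are annihilated by $\Delta+\omega$. Testing $\psi$ against them in Green's identity gives, with $H=1+\eta$,
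\begin{gather}
\Big\langle \frac{\sin kH}{k}\,q\sqrt{1+\eta_x^2}-\mu\cos kH+\Upsilon\Big\rangle=0,\label{eq:mode0}\\
\Big\langle\cos\kappa x\Big(\frac{\sinh mH}{m}\,q\sqrt{1+\eta_x^2}+\frac{\omega\mu}{m^2}\cosh mH\Big)\Big\rangle=0.\label{eq:mode1}
\end{gather}
Suppose that $b\ne0$, and put $q_a=\sqrt{1-2a}$. Dividing \eqref{eq:mode1} by $b$, we find
\[
\begin{aligned}
\omega\mu&=q_a^{-1}-q_am\coth(m(1+a))+O(b^2)\\
&=1-m\coth m+(c+c^2+o(1))a+O(b^2),
\end{aligned}
\]
where $o(1)$ refers to $(a,b,\mu,m)\to(0,0,\mu_*,1)$. The expression averaged in \eqref{eq:mode0} has the expansion
\[
P\Big[(c-1+\omega\mu)\eta-\tfrac12(\omega+1+c+c^2+o(1))\eta^2+\tfrac12(1+o(1))\eta_x^2\Big].
\]
Substituting for $\omega\mu$ and averaging, we obtain
\[
\tfrac12(\omega+1-c-c^2)a^2+\tfrac14(c+c^2)b^2=(c-m\coth m)a+o(a^2+b^2).
\]
The left side is positive definite, because $c+c^2<4<\omega$. In a fixed neighbourhood, all solutions with $b\ne0$ therefore satisfy
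\[
|a|+|b|+|\mu-\mu_*|\le C|m-1|.
\]
By local analyticity, the points with $b\ne0$ are dense on the global curve. For $m$ close to $1$, the curve can thus never reach the boundary of that neighbourhood.
\end{proof}

\section{Global bifurcation}\label{sec:global}
We first specify the limits. A sequence of monotone waves with $g=1$ \emph{converges to a limiting wave} if the following hold. The constants $h$, $Q$, $\Upsilon$ converge, the first two to positive limits. The functions $f$ and $\hat\psi$ converge smoothly on compact subsets of $\overline\Sigma$, except possibly at the crests $ih+L\mathbb Z$. The limit $f$ is univalent on $\Sigma^*$, and away from the excepted points $f'\ne0$ and \eqref{eq:conformal} holds. Finally, the limiting arc $S^+$ stays off the bed and is a graph
\[
x=X(y)\in(0,L/2],\qquad y_{\rm tr}<y<y_{\rm cr}.
\]
The limit is \emph{touching} if $X(y)=L/2$ for some $y>y_{\rm tr}$. It is \emph{extreme} if
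\[
y_{\rm cr}=Q,\qquad |\nabla\psi|^2\le C(Q-y),\qquad \lim_{y\uparrow Q}\frac{X(y)}{Q-y}=\sqrt3,
\]
so that the crest is a stagnation point with a corner of $120^\circ$. The crests are excepted only for an extreme limit.

\begin{theorem}[Global bifurcation]\label{thm:main}
Let $g=1$, $\mu\in\R$ and $\kappa>0$. Choose the parameter in either of the following ways.
\begin{enumerate}[(I)]
\item The parameter is $h\in(0,h_0)$, and $Q=Q(h)>h$ is analytic, with $Q\to h_0$ as $h\to h_0$, while $Q\to0$ and $Q/h\to\infty$ as $h\to0$. An example is $Q=\sqrt{h_0h}$, for any $h_0>0$.
\item The function $\gamma$ is bounded, $h>0$ is fixed, and the parameter is $Q\in(h,\infty)$.
\end{enumerate}
Then there is a continuous curve of waves, indexed by $t\in[0,\infty)$, with these properties:
\begin{enumerate}[(i)]
\item The wave at $t=0$ is laminar, and all the others are monotone.
\item The parameter stays in a compact subset of its interval.
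\item Every sequence $t_j\to\infty$ has a subsequence along which the waves converge to a limiting wave that is extreme or touching.
\end{enumerate}
\end{theorem}

\begin{remark}
A touching wave overhangs. In the class of graphs considered in \cite{Varholm}, the curve therefore either reaches a vertical tangent or tends to an extreme wave. The proof shows that (ii) and (iii) hold along every ray of monotone waves. For constant $\gamma$, case (II) is the normalization of \cite{CSV}, so this gives the dichotomy conjectured there, with convergence along subsequences.
\end{remark}

The proof needs three ingredients: bounds on the velocity and the parameter, compactness away from stagnation, and a description of a stagnant crest. We take them in that order.

\subsection{A priori bounds}
Write $z=x+iy$. Let $\Omega^*$ be the union of $\Omega$, $B$ and the reflection of $\Omega$ in $B$. The function $W=\psi_y+i\psi_x$ is real on $B$, so it extends continuously to $\Omega^*$ by $W(\bar z)=\overline{W(z)}$. In $\Omega$ we have $\bar\partial W=-\frac i2\gamma(\psi)$.

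\begin{lemma}[Velocity]\label{lem:velocity}
If $\Omega\subset\{y\le H\}$, then $W$ is the sum of a periodic holomorphic function and a continuous function bounded by $\frac12C_0H\|\gamma(\psi)\|_\infty$, where $C_0$ is absolute. Moreover,
\[
\|\nabla\psi\|_\infty\le\max q+C_0H\|\gamma(\psi)\|_\infty,\qquad
\|\nabla\psi\|_\infty\le C(H,R)\big(\max q+|\gamma(\mu)|\big).
\]
\end{lemma}
\begin{proof}
Let $U$ be bounded and continuous on $\overline{\Omega^*}$, with $\bar\partial U=A$ bounded. Extend $A$ by zero and convolve it with $e^{-z^2/H^2}/(\pi z)$. The result $U_1$ is continuous, satisfies $\bar\partial U_1=A$, and is bounded by $C_0H\|A\|_\infty$ on $\Omega^*$. The Phragm\'en--Lindel\"of principle, applied to $U-U_1$, gives
\begin{equation}\label{eq:PL}
\|U\|_\infty\le\sup_{\partial\Omega^*}|U|+2C_0H\|A\|_\infty .
\end{equation}
Taking $U=W$ proves the decomposition and the first bound.

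Now take $U=We^{-i\alpha z}$ with $\alpha>0$, so that $|U|=|W|e^{\alpha y}$. Integrating $\psi_y$ upwards from a point of $\Omega$ to $S$ gives $|\psi-\mu|e^{\alpha y}\le\|U\|_\infty/\alpha$. Hence
\[
2|A|\le e^{\alpha H}|\gamma(\mu)|+R\|U\|_\infty/\alpha
\]
in $\Omega$. The same holds in the reflection, where the weight is smaller. For $\alpha=2C_0HR+1$, the last term can be absorbed in \eqref{eq:PL}.
\end{proof}

In particular, $\psi$ and $\nabla\psi$ are bounded independently of $\kappa$ whenever $Q$ and $Q/g$ are bounded.

\begin{lemma}[Near the stagnation level]\label{lem:top}
Let $g=1$, and let $Q$ range over a compact subset of $(0,\infty)$. There is a constant $K$, independent of $\kappa$, such that
\begin{equation}\label{eq:bernstein}
|\nabla\psi|^2\le K(Q-y),\qquad|\psi_y|\le\max q+K(Q-y)\qquad\text{in }\Omega.
\end{equation}
For fixed $\kappa$, the speed at the trough of a monotone wave is bounded away from zero.
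\end{lemma}
\begin{proof}
We have $\Delta|\nabla\psi|^2\ge-2R|\nabla\psi|^2\geq-C$ and $|\Delta\psi_y|\le C$. Put $p=K(Q-y)-\frac C2(Q-y)^2$. The functions $|\nabla\psi|^2-p$ and $\pm\psi_y-\max q-p$ are subharmonic, and they are nonpositive on $\partial\Omega$ if $K$ is large. This proves \eqref{eq:bernstein}.

Suppose that the trough speed $\epsilon=\max q$ is small, so that $y_{\rm tr}=Q-\epsilon^2/2$. In \eqref{eq:stability}, take $\varphi=\sin(\kappa x)\chi(y)$, where $\chi$ rises linearly from $0$ at $y_{\rm tr}-\epsilon$ to $1$ at $y_{\rm tr}$ and is constant elsewhere. As $n_y\,dS=dx$, the left side equals $L/4$. On the support of $\varphi$ we have $|\psi_y|\le C\epsilon$, so the right side is $O(\epsilon)$. Thus $\epsilon$ cannot be small.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
There is an absolute $\epsilon>0$ with the following property. A wave with $g=1$ and maximal height $Y$ is laminar if
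\[
Y\|\gamma(\psi)\|_\infty\le\epsilon\sqrt Q\quad\text{and}\quad h\le\epsilon Q .
\]
\end{lemma}
\begin{proof}
All constants in this proof are absolute. Lemma~\ref{lem:velocity} gives $|\nabla\psi|\le C\sqrt Q$. By \eqref{eq:mean} the lowest point of $S$ has height at most $h$, so $|\mu-\Upsilon|\le C\sqrt Q\,h$. The maximum principle then gives $|\psi-\mu|\le C\sqrt Q(h+\epsilon Y)$.

The surface has a point at height $y_1=\min(Y,Q/2)\ge Y/2$. Let $\varphi$ be a standard cutoff for the disc of radius $y_1/2$ around this point. Since $q\ge\sqrt{Q/2}$ in that disc, Green's identity yields
\[
c\sqrt Q\,Y\le\int_S\varphi q\,dS=\int_\Omega\big(\varphi\Delta\psi-(\psi-\mu)\Delta\varphi\big)\le C\sqrt Q(h+\epsilon Y).
\]
Hence $Y\le Ch\le C\epsilon Q$, and $q=\sqrt{2Q}(1+O(\epsilon))$ on $S$.

On $S$ we have $W=q\overline{f'}/|f'|$. This has winding number zero over a period, because $\log f'$ is periodic. The holomorphic part of $W$ differs from $W$ by $O(\epsilon\sqrt Q)$, so by the argument principle it has no zeros in $\Omega^*$. The maximum and minimum modulus principles now give $|\nabla\psi|=\sqrt{2Q}(1+O(\epsilon))$ throughout $\Omega$.

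Let $\theta$ be the periodic function $\arg W$, minus its constant value on $B$. Then $|\nabla\psi|^2\nabla\theta=\psi_y\nabla\psi_x-\psi_x\nabla\psi_y$. This field is divergence free, and by \eqref{eq:robin} its normal component on $S$ is $n_x=\pm\sin\theta$. Integrating over one period,
\[
Q\|\nabla\theta\|_2^2\le C\int_S\theta^2\,dS .
\]
The divergence theorem for $\theta^2(\psi-\mu)\nabla\psi$, with $|\psi-\mu|\le C\sqrt Q\,Y$, gives $\|\theta\|_2\le CY\|\nabla\theta\|_2$. The divergence theorem for $\theta^2\nabla\psi$ then gives $\int_S\theta^2\,dS\le CY\|\nabla\theta\|_2^2$. Since $Y\le C\epsilon Q$, we conclude that $\theta\equiv0$, and so $\psi_x\equiv0$.
\end{proof}

\begin{proposition}[Parameter bounds]\label{prop:parameters}
In case \textup{(I)} of Theorem~\ref{thm:main}, $h$ is bounded away from zero on the non-laminar waves, uniformly in $\kappa$. In case \textup{(II)}, $Q$ is bounded on the monotone waves.
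\end{proposition}
\begin{proof}
In case (I), $\gamma(\psi)$ is uniformly bounded and $Y<Q$. Lemma~\ref{lem:rigid} therefore applies for small $h$.

In case (II), let $K=\sup|\gamma|$ and let $Q$ be large. Lemma~\ref{lem:velocity} gives $|\psi-\mu|\le CQ^2$. The set $\Omega\cap\{|x|<L/2,\ y>y_{\rm tr}\}$ is bounded by $S$ and a horizontal segment, and $y_{\rm tr}\le h$. In this set, the maximum principle gives
\[
|\psi-\mu|\le\tfrac K2\big(\tfrac{L^2}4-x^2\big)+CQ^2e^{-\kappa(y-y_{\rm tr})/4}\cos(\kappa x/4).
\]
Thus $|\psi-\mu|\le C$ above the level $y_1=h+C\log Q$. Suppose that $Y>y_1+1$, and use Green's identity over one period with a bump function $\varphi(y)$ supported in $(y_1,y_1+1)$. This gives $c\sqrt{Q-y_1-1}\le\int_S\varphi q\,dS\le C$, which is false for large $Q$. Hence $Y\le C\log Q$, and Lemma~\ref{lem:rigid} applies again.
\end{proof}

\subsection{Verification of the compactness property}
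Let $\D_\rho(w)$ be the disc of radius $\rho$ about $w$. We apply the Koebe distortion theorem \cite{Pommerenke} to discs in $\Sigma^*$, and use $\langle f'\rangle=1$. For $h$ in a compact subset of $(0,\infty)$, this bounds $\log f'$ away from $\partial\Sigma^*$, and gives
\begin{equation}\label{eq:koebe}
|f'(w)|\ge c(h-\zeta)\qquad\text{in }\Sigma.
\end{equation}
It remains to obtain estimates up to $T$. Monotonicity is not needed for this.

\begin{proposition}[Compactness]\label{prop:compact}
Let $(h,Q,g)$ range over a compact subset of $(0,\infty)^3$. The following hold uniformly over all waves and all $w_0\in T$.
\begin{enumerate}[(i)]
\item The area of $f(\D_\rho(w_0)\cap\Sigma)$, and the oscillation of $q$ on $\D_\rho(w_0)\cap T$, tend to zero with $\rho$.
\item For each $\delta>0$ there is a $\rho>0$ such that, if $q(w_0)\ge\delta$, then $\log f'$ and $\hat\psi$ are bounded in every $C^k(\D_\rho(w_0)\cap\overline\Sigma)$.
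\end{enumerate}
\end{proposition}
\begin{proof}
(i) The area of one period of $\Omega$ is bounded. By the length--area argument, there is a radius $\rho'\in(\rho,\sqrt\rho)$ for which $f(\partial\D_{\rho'}(w_0)\cap\Sigma)$ has length $\ell\le C|\log\rho|^{-1/2}$. Let $U=f(\D_{\rho'}(w_0)\cap\Sigma)$ be the cap that this arc cuts off. The pressure
\[
p=Q-gy-\tfrac12|\nabla\psi|^2-\int_\mu^\psi\gamma
\]
is bounded and vanishes on $S$. The flux of vertical momentum, $(-\psi_x\psi_y,\ \psi_x^2+p)$, is bounded, has divergence $-g$, and has no normal component on $S$. Therefore $g|U|\le C\ell$. The divergence theorem for $\nabla\psi$ next gives
\[
\int_{S\cap\partial U}q\,dS\le C\ell+C|U|\le C\ell .
\]
This proves (i), since $|d(q^3)|\le3gq\,dS$ along $S$.

(ii) Constants may now depend on $\delta$. By (i), we can take $\rho$ so small that $q\ge\delta/2$ on $\D_\rho(w_0)\cap T$, and that the area $A$ of $f(\D_\rho(w_0)\cap\Sigma)$ is as small as we wish. From \eqref{eq:conformal}, the positive function $N=q\sigma$ satisfies
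\begin{equation}\label{eq:green}
N(w)=\frac{\mu-\Upsilon}h-\int_\Sigma P(w,w')\gamma(\hat\psi)|f'|^2\,dA(w'),\qquad w\in T.
\end{equation}
Here $P$ is the Poisson kernel of the strip, and $|\partial_\xi^jP|\le C_j|w-w'|^{-1-j}e^{-c|\xi-\xi'|}$.

\emph{Upper bound.} Let $w_1$ maximize $(\rho-|w-w_0|)|f'(w)|$ on $\D_\rho(w_0)\cap\overline\Sigma$. Put $d=\rho-|w_1-w_0|$ and $m=|f'(w_1)|$, so that $|f'|\le2m$ on $\D_{d/2}(w_1)\cap\Sigma$. For $w\in T\cap\D_{d/4}(w_1)$ and any $s>0$,
\[
\int_{\D_{d/4}(w)\cap\Sigma}\frac{|f'|^2}{|w-w'|}\,dA(w')\le4\pi m^2s+\frac As .
\]
Choose $s=\sqrt A/m$. Then \eqref{eq:green} gives $\sigma\le M:=C(d^{-1}+m\sqrt A)$ on $T\cap\D_{d/4}(w_1)$. The function $(|f'|-M)^+$, extended by zero above $T$, is subharmonic in $\D_{d/4}(w_1)$. The mean value inequality thus gives $m\le M+C\sqrt A/d$. For small $A$ it follows that $md\le C$. Hence $|f'|\le C$ on $\D_{\rho/2}(w_0)\cap\Sigma$.

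\emph{Lower bound.} We work in successively smaller half-discs about $w_0$, of fixed radii, and put $\sigma_0=\sigma(w_0)$. By \eqref{eq:green} and the upper bound, $N$ and $\sigma$ are bounded in $C^{3/4}$. The maximum principle for $f'(w)\big(\sigma_0^{4/3}+i(w-w_0)\big)^{-3/4}$ then gives
\[
|f'(w)|\le C\big(\sigma_0+|w-w_0|^{3/4}\big).
\]
Insert this in \eqref{eq:green}, and split the integral at $|w'-w_0|=2|s|$. For small real $s$, we get
\[
|N(w_0+s)+N(w_0-s)-2N(w_0)|\le C(\sigma_0^2|s|+s^2).
\]
Because $N>0$, this implies $\sigma(w_0+s)\le C(\sigma_0+s^2)$. By the maximum principle, $f'(w)\big(\sqrt{\sigma_0}+i(w-w_0)\big)^{-2}$ is therefore bounded. If $\sigma_0$ is small, we may evaluate it at $w=w_0-i\sqrt{\sigma_0}$, and \eqref{eq:koebe} gives $c\sqrt{\sigma_0}\le C\sigma_0$. Thus $\sigma_0\ge c$. The same argument applies at neighbouring points of $T$.

\emph{Higher derivatives.} The harmonic function $\log|f'|$ is locally bounded in $L^1$, by \eqref{eq:koebe} and the upper bound. Its boundary values $\log\sigma$ are bounded in $C^{3/4}$, so $\log f'$ is bounded in $C^{3/4}$ near $w_0$. Schauder estimates for \eqref{eq:conformal} then bound $\hat\psi$ in $C^{2,3/4}$, and hence $\sigma=\hat\psi_\zeta/q$ in $C^{1,3/4}$. Iteration completes the proof.
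\end{proof}

Any sequence of waves as in Proposition~\ref{prop:compact} thus has a subsequence along which $q$ and $\im f$ converge uniformly on $T$. The functions $f$ and $\hat\psi$ converge smoothly away from the zeros of the limiting $q$, and the limit $f$ is univalent on $\Sigma^*$. A boundary point cannot have the same image as a point of $\Sigma^*$. In particular, the limiting surface meets neither the bed nor the segment below $f(ih)$ on $x=0$. If the limiting $q$ has no zeros, the limit is either a wave or a smooth solution whose surface touches itself.

\subsection{The stagnant crest}
We use the monotonicity formula of V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW}, and include its short derivation. Degenerate crests are excluded by \eqref{eq:stability}, so no sign condition on $\gamma$ is needed. Stability is used for a similar purpose in \cite{KW}.

\begin{proposition}[Stokes corner]\label{prop:corner}
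Consider a sequence of monotone waves with $g=1$ and fixed $\kappa$. If $(h,Q)$ converges in $(0,\infty)^2$ and the crest speed tends to zero, then a subsequence converges to an extreme wave.
\end{proposition}
\begin{proof}
Pass to a subsequence as above. The limiting height on $T$ is continuous and nonincreasing for $0\le\xi\le L/2$. It equals $Q$ at $\xi=0$, and by Lemma~\ref{lem:top} it is less than $Q$ at $\xi=L/2$. The smooth part of the surface is therefore not horizontal, so $\psi_x\not\equiv0$. Hence $\psi_x>0$ in $D$, and by \eqref{eq:robin} also on the part of $S^+$ below $y=Q$. The bounds \eqref{eq:bernstein} pass to the limit. So does \eqref{eq:stability}, since $|f'|^2$ converges in $L^1$ over a period by Proposition~\ref{prop:compact}.

Suppose that the height equals $Q$ on an interval of $T$. By reflection, $f$ is analytic there, and $f'>0$. The surface then has a flat piece, on which $\psi=\mu$ and $\nabla\psi=0$ by \eqref{eq:bernstein}. This gives $\psi_x=\psi_{xy}=0$ on that piece, contradicting the Hopf lemma. So only the crests reach the level $Q$, and $S^+$ is a smooth graph $x=X(y)$.

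Move the origin to $(0,Q)$. Let $v=\psi-\mu$ in $\Omega$, and $v=0$ outside. Near the origin we have $\Omega=\{|x|<X(y),\ y<0\}$ and
\[
|\nabla v|\le C|y|^{1/2},\qquad |v|\le C|y|^{3/2},\qquad v_x\ge0\text{ for }x>0.
\]
In particular $v\le0$. Regard $z$ as a vector. The field $z(|\nabla v|^2-2y)-2(z\cdot\nabla v)\nabla v$ has no normal component on $S$, and its divergence in $\Omega$ is $-6y+2\gamma(\psi)\,z\cdot\nabla v$. Integrate this divergence, and that of $v\nabla v$, over $\D_r(0)\cap\Omega\cap\{y<-\epsilon\}$, and let $\epsilon\to0$. The two identities show that the bounded function
\[
M(r)=r^{-3}\int_{\D_r\cap\Omega}(|\nabla v|^2-2y)-\frac32r^{-4}\int_{\partial\D_r}v^2
\]
satisfies, for almost every small $r$,
\[
M'(r)=2r^{-5}\int_{\partial\D_r}\big(z\cdot\nabla v-\tfrac32v\big)^2+O(r^{-1/2}).
\]
Hence $|z|^{-5}(z\cdot\nabla v-\frac32v)^2$ is integrable near the origin.

Put $v_r(z)=r^{-3/2}v(rz)$, and let $\Omega_r$ and $S_r$ be the rescaled domain and surface. Along a subsequence of any sequence $r\to0$, the functions $v_r$ converge locally uniformly to some $v_0$. By the integrability just shown, $v_0$ is homogeneous of degree $3/2$. On compact subsets of $\{y<0\}$,
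\[
\Delta v_r=O(r^{1/2})-\sqrt{2|y|}\,dS_r .
\]
Since $S_r$ is connected, it eventually avoids every compact subset of $\{y<0\}$ that is disjoint from the support of $\Delta v_0$.

If $v_0=0$, then $\Omega_r$ exhausts the lower half-plane, and $\nabla v_r\to0$ there, locally boundedly. Inequality \eqref{eq:stability} is invariant under our scaling. In the limit it gives $\int\varphi(x,0)^2\,dx\le0$ for every $\varphi\in C_c^\infty(\{x>0\})$, which is absurd.

So $v_0\not\equiv0$. By homogeneity, evenness and monotonicity in $x$, the set $\{v_0<0\}$ is a sector centred on the negative $y$-axis. In it $v_0$ is harmonic of degree $3/2$, so its opening is $120^\circ$. The support of $\Delta v_0$ consists of the two rays $|x|=-\sqrt3y$.

For $-2\le y\le-\frac12$, the right half of $S_r$ is the graph of the continuous function $X(ry)/r$. This graph has points converging to the ray, and it eventually avoids each compact set disjoint from the ray. It therefore converges to the ray uniformly. Thus $X(-r)/r\to\sqrt3$.
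\end{proof}

\subsection{Construction of the curves}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first compute the sign of $E_1$ on the laminar flows near the ends of $J$. At one end $\lambda\to0$, so $r\to\infty$ and $E_1<0$. At the other end $E_1>0$, for the following reasons. In case (I), we have $hr\to0$ as $h\to0$, and the form associated with \eqref{eq:SL} is at least $(1-Rh^2-|r|h)\int\Phi'^2$. In case (II), $\min\overline\psi'\to\infty$ as $Q\to\infty$, and for $\Phi=\overline\psi'\varphi$ the form is at least $\int\overline\psi'^2\varphi'^2-\varphi(h)^2$.

Where $E_1>0$, every $d_n$ is positive, so Proposition~\ref{prop:parity} applies. The zeros of $E_1$ are zeros of $d_1$ and lie in a compact subset of $J$, so they are finite in number. Near each of them $\sgn d_1=\sgn E_1$. Hence $d_1$ changes sign at an odd number of these zeros, and the corresponding flows belong to $\mc S$.

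By Lemma~\ref{lem:nodal}, the components through these flows contain no laminar flow with $E_1\neq0$. By Proposition~\ref{prop:parity}, they cannot all be compact. Take a ray in a non-compact one, starting from a laminar flow, and discard the part before its last laminar point. The sign of $\psi_x$ in $D$ is constant along the remainder. After a shift by $L/2$ if necessary, we have (i).

Proposition~\ref{prop:parameters} keeps the parameter away from one end of $J$. At the other end, \eqref{eq:mean} gives $\langle q^2\rangle=2(Q-h)\to0$. By Proposition~\ref{prop:compact}(i), this would force $q\to0$ uniformly, contrary to Lemma~\ref{lem:top}. This proves (ii).

Now let $t_j\to\infty$, and pass to a subsequence along which the parameter and the crest speed converge. If the crest speed tends to zero, Proposition~\ref{prop:corner} applies. Otherwise $q$ is bounded away from zero, and a subsequence converges smoothly. Its limit is not in $\mc O$, because a ray leaves every compact set. So the limiting surface touches itself.

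This limit has $\psi_x\ge0$ and $\psi_x\not\equiv0$, so its height decreases strictly along $S^+$, by \eqref{eq:robin} and the Hopf lemma. The arc $S^+$ lies in $\{0<x\le L/2\}$. The contact must therefore be on the line $x=L/2$, above the trough.
\end{proof}

The curve in Theorem~\ref{thm:main} starts where $E_1=0$. At other bifurcation points monotonicity is not available, but loops can still be avoided by using gravity, or equivalently the Froude number, as the parameter. Neither a simple kernel nor transversality is required. After redefining $\kappa$, this covers every bifurcation point in \cite{Varholm}.

\begin{theorem}[Arbitrary bifurcation points]\label{thm:all}
Fix $h$ and $\lambda>0$, and let $g\in(0,\infty)$ be the parameter, with $Q=\frac12\lambda^2+gh$. Suppose that $d_1=0$ at $g=1$. Then a ray in $\mc S$ starts from this laminar flow, and along some sequence $t_j\to\infty$ one of the following occurs:
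\begin{enumerate}[(A)]
\item $\min q\to0$;
\item the waves converge smoothly to a solution whose surface touches itself;
\item $g\to0$ or $g\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
The profile $\overline\psi$ does not depend on $g$. Each $d_n$ is thus affine in $g$, and it is not identically zero, since $u(h)$ and $u'(h)$ cannot both vanish. So $d_1$ changes sign exactly once. By Proposition~\ref{prop:parity}, the component through that point is not compact. If (A) and (C) fail along a ray in it, Proposition~\ref{prop:compact} gives (B).
\end{proof}

For linear $\gamma$, the rescaling $\psi\mapsto\psi/\sqrt g$ turns these into waves with $g=1$ and the same vorticity distribution.

\section{Properties of the global curve}\label{sec:properties}
For short waves we can decide between the two limits. Let $\overline\psi_0$ solve
\[
\overline\psi_0''+\gamma(\overline\psi_0)=0,\qquad \overline\psi_0(h_0)=\mu,\qquad\overline\psi_0'(h_0)=0,
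\]
and let $N$ be the number of simple zeros of $\overline\psi_0'$ in $(0,h_0)$.

\begin{theorem}[Extreme waves with critical layers]\label{thm:short}
In case \textup{(I)} of Theorem~\ref{thm:main}, let $\kappa$ be sufficiently large. Then all waves on the curve are graphs with slope less than $2$, and every limiting wave is extreme and not touching. The waves with $t>0$, and the limiting waves, have at least $N$ critical layers.
\end{theorem}

For $\gamma(t)=\omega t$ with $\omega>0$, and $\mu\ne0$, we have $N=\lceil h_0\sqrt\omega/\pi\rceil-1$. Extreme waves thus exist with arbitrarily many critical layers.

The proof rests on a slope bound modelled on that of Strauss and Wheeler \cite{SW}, who control the sign of $\psi_{xy}$ in flows without stagnation. We work with the quotient $\psi_{xy}/\psi_x$, which obeys a maximum principle across critical layers.

\begin{lemma}[Slope]\label{lem:slope}
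Let $g=1$, let $Q$ range over a compact subset of $(0,\infty)$, and let $\kappa$ be large. A monotone wave whose surface is a graph of slope at most $2$ has $q^2\le C/\kappa$, and its slope is at most $1+C\kappa^{-1/2}$.
\end{lemma}
\begin{proof}
Write $u=\psi_y$ and $v=\psi_x$. On $S^+$, let $s=v/u\in(0,2]$ be the absolute slope, and put
\[
\partial=\partial_x-s\partial_y,\qquad a=u^{-2},\qquad\varpi=\gamma(\mu)/u.
\]
Applying the tangential derivative $\partial$ to Bernoulli's equation gives
\begin{equation}\label{eq:oblique}
(1-s^2)v_y+2sv_x=(a-\varpi)v\qquad\text{on }S.
\end{equation}
The vector $(2s,1-s^2)$ points out of $\Omega$.

\emph{The speed.} For large $\kappa$, the function $V=e^{\kappa y/10}\sin(\kappa x/4+\pi/8)$ is positive on $\overline D$, with $(\Delta+\gamma'(\psi))V<0$ and $V_x\ge\kappa V/10$. The maximum of $v/V$ is therefore attained on $S^+$. At that point, \eqref{eq:oblique} gives
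\[
a-\varpi\ge(1-s^2+2s)\kappa/10\ge\kappa/10,
\]
and so $q^2\le5u^2\le C/\kappa$. Since $q^2$ varies by at most $4\pi/\kappa$ along $S$, the bound holds everywhere. Consequently
\begin{equation}\label{eq:large}
a\ge c\kappa,\qquad|\varpi|\le Ca^{1/2}.
\end{equation}

\emph{An identity.} By the Hopf lemma and Serrin's edge-point lemma \cite{Serrin}, $v$ is $x(L/2-x)y$ times a smooth positive function on $\overline D$; see also \cite[Lemma 2.1]{Kozlov}. At the two upper corners, one uses that $v_x=0$ would imply $v_{xy}=0$, by differentiation of \eqref{eq:oblique}. Thus $\rho=v_y/v$ is smooth on $\overline D\setminus B$, is even across the vertical sides, and tends to $+\infty$ at the bed. With $A=v_x/v$, we have $A_y=\rho_x$ and
\begin{gather}
A_x+\rho_y+A^2+\rho^2+\gamma'(\psi)=0,\notag\\
\Delta\rho+2A\rho_x+2\rho\rho_y+\gamma''(\psi)u=0.\label{eq:rho}
\end{gather}
On $S^+$ we have
\begin{gather}
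(1-s^2)\rho+2sA=a-\varpi,\label{eq:bc}\\
\partial u=su(\rho+sA+\varpi),\qquad \partial s=s\big((1-s^2)A-2s\rho-s\varpi\big),\label{eq:ds}\\
\partial A=-(1+s^2)\rho_y-s\,\partial\rho-A^2-\rho^2-\gamma'(\mu).\notag
\end{gather}
Apply $\partial$ to \eqref{eq:bc}, divide by $s$, and use \eqref{eq:bc} to eliminate $a$. The result is
\begin{equation}\label{eq:identity}
(1-3s^2)\frac{\partial\rho}s-2(1+s^2)\rho_y=2\gamma'(\mu)-2s^2(A^2+\rho^2)-3\varpi(\rho+sA)-\varpi^2 .
\end{equation}
The quantities $sA=v_x/u$ and $\partial\rho/s$ extend continuously to the crest and the trough.

\emph{A lower bound for $\rho$.} By Lemma~\ref{lem:velocity}, we can choose $k>0$, independent of $\kappa$, with $2k^2>\|\gamma''(\psi)u\|_\infty$. We claim that $Z=\rho+k(1+y)\ge0$. If not, $Z$ has a negative minimum at some point, where $\rho<-k$.

Suppose that this point is not on $S$. Then $\rho_y=-k$ and $\Delta\rho\ge0$. Also $A\rho_x\ge0$, since it vanishes in the interior and has the limit $\rho_{xx}$ on a vertical side. This contradicts \eqref{eq:rho}. The point is not the trough either, as there $sA\le0$, and \eqref{eq:bc} gives $\rho>0$.

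So the point lies on $S^+$ or is the crest, and $\rho_y\le-k$ there. On $S^+$ we have $\partial\rho/s=k$, while at the crest $s=0$ and $\partial\rho/s\ge k$. In both cases, the left side of \eqref{eq:identity} is at least $(3-s^2)k\ge-k$. On the other hand,
\[
s^2(A^2+\rho^2)\ge c\big(a^2+\rho^2+(sA)^2\big).
\]
For $s\ge\frac12$, this follows directly from \eqref{eq:bc} and \eqref{eq:large}. For $s\le\frac12$, these give $2sA\ge\frac12a+\frac34|\rho|$, because $\rho<0$. By \eqref{eq:large}, the right side of \eqref{eq:identity} is then at most $2R-c\kappa^2$. For large $\kappa$ this is a contradiction, and the claim follows.

\emph{The slope.} At a maximum of $s$ we have $\partial s=0$. Eliminating $A$ between \eqref{eq:bc} and \eqref{eq:ds} gives
\[
(s^2-1)a=-(1+s^2)^2\rho-(1+s^2)\varpi\le25k(1+Q)+5|\varpi|.
\]
The bound on the slope now follows from \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
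By Proposition~\ref{prop:parameters}, $Q$ stays in a compact subset of $(0,\infty)$ that is independent of $\kappa$. The maximal inclination $\max_T|\arg f'|$ is continuous along the curve and vanishes at $t=0$. By Lemma~\ref{lem:slope}, it never equals $\arctan2$. No limiting wave can then be touching, so every one of them is extreme.

Since $q^2\le C/\kappa$, the quantities $h$, $Q$ and $y_{\rm tr}$ tend to $h_0$ as $\kappa\to\infty$, uniformly along the curve. The stream functions are uniformly Lipschitz and their period tends to zero, so any limit of them is independent of $x$. By \eqref{eq:bernstein}, such a limit has the Cauchy data $(\mu,0)$ at $h_0$. Hence $\psi\to\overline\psi_0$ in $C^2$ on compact subsets of $\{0<y<h_0\}$, uniformly over the curve and its limiting waves.

Near each simple zero of $\overline\psi_0'$ there is therefore a graph on which $\psi_y=0$ and $\psi_{yy}\ne0$. It meets the lines $x=0$ and $x=L/2$ in stagnation points at which $\psi_{xy}=0$. By the Hopf lemma, $\psi_{xx}$ is positive at the first of these and negative at the second. One of them is thus a non-degenerate extremum of $\psi$, surrounded by closed streamlines.
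\end{proof}

Some questions remain open. Outside the short-wave regime, we do not determine which of the two limits occurs. Our curves come from degree theory, so we do not claim the uniqueness or the local analytic parametrization obtained in \cite{Varholm}. If $E_1$ has several zeros, Theorem~\ref{thm:main} does not say at which one the curve starts. Finally, we have not excluded alternative (C) in Theorem~\ref{thm:all}.

\end{document}
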